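\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\acc}{\operatorname{acc}}
\newcommand{\rej}{\operatorname{rej}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\GAP}{\mathrm{GAP}}
\newcommand{\bF}{\mathbf{F}}

\title{Tight hardness of clique approximation\\ for monotone circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study monotone circuits that accept a random clique on $\beta$ vertices and reject the random graph $\G_{n,p}$ with $p=n^{-2/(\alpha-1)}$, which is unlikely to contain an $\alpha$-clique. B{\l}asiok and Meierh\"ofer proved that such circuits have size $n^{\Omega(\delta^2\alpha)}$ when $\alpha\beta<n^{1-\delta}/\log n$, and gave an upper bound of the same form when $\beta\ge n^{1-\delta}$. These conditions are a factor $\alpha\log n$ apart, and the lower bound says nothing once $\alpha\beta>n$.

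We remove the restriction on the product $\alpha\beta$. For an absolute constant $C$ and all $3\le\alpha\le\beta\le n/\log^C n$, writing $\beta=n^{1-\delta}$, the smallest such circuit has size $n^{\Theta(\delta+\delta^2\alpha)}$. The lower bound also holds for monotone real circuits. It follows that approximating the clique number within a factor $r$ has monotone complexity $2^{\tilde\Theta(n/r)}$, where the previous lower bound was $2^{\tilde\Omega(\sqrt{n/r})}$.
\end{abstract}

\section{Introduction}

A monotone circuit computes a Boolean function using only $\land$ and $\lor$ gates. Exponential lower bounds are known in this model with no restriction on depth, and the clique function has been the standard test case since Razborov~\cite{Raz85} introduced the approximation method.

Alon and Boppana~\cite{AB87} showed that the method also gives hardness of approximation. Separating graphs with a $\beta$-clique from graphs with no $\alpha$-clique takes size $n^{\Omega(\delta\sqrt\alpha)}$ when $\sqrt\alpha\,\beta<n^{1-\delta}/\log n$. Rossman~\cite{Ros14} introduced robust sunflowers in order to treat Erd\H{o}s--R\'enyi graphs. Cavalar, Kumar and Rossman~\cite{CKR22} used them to prove an $n^{\Omega(k)}$ bound for $k$-clique with $k\le n^{1/3-\varepsilon}$.

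B{\l}asiok and Meierh\"ofer~\cite{BM25} brought in the sunflower bounds of Alweiss, Lovett, Wu and Zhang~\cite{ALWZ21}. They proved a lower bound $n^{\Omega(\delta^2\alpha)}$ for the gap problem, on average over natural distributions, provided that
\begin{equation}\label{eq:old}
\alpha\beta<n^{1-\delta}/\log n .
\end{equation}
For $k$-clique this covers $k\le n^{1/2-\varepsilon}$, a range that de Rezende and Vinyals~\cite{RV25} also reached by lifting. The recent lower bounds for perfect matching~\cite{CGRSS25,Rao26} likewise have exponent at most $\sqrt n$. To our knowledge, no bound of the form $n^{\Omega(\alpha)}$ was known for the gap problem when $\alpha\beta>n$.

\subsection{Our results}

We use the two problems of~\cite{BM25}. The input is a graph on $[n]$, with one variable for each pair of vertices.

\begin{definition}
A circuit solves $\GAP_{\alpha,\beta}$ if it accepts all graphs with a $\beta$-clique and rejects all graphs with no $\alpha$-clique.

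Let $\mathcal T^+_\beta$ be a clique on $\beta$ uniformly random vertices, with the other vertices isolated. Let $\mathcal T^-_\alpha$ be $\G_{n,p}$ with $p=n^{-2/(\alpha-1)}$. A circuit solves $\mathcal D(\mathcal T^-_\alpha,\mathcal T^+_\beta)$ if it accepts $\mathcal T^+_\beta$ and rejects $\mathcal T^-_\alpha$, each with probability at least $2/3$.
\end{definition}

The expected number of $\alpha$-cliques in $\mathcal T^-_\alpha$ is at most $1/\alpha!$. So for $\alpha\ge3$, a circuit for the first problem also solves the second.

Our lower bound applies to \emph{monotone real circuits}~\cite{Pud97,HC99}. In these, each gate may compute any nondecreasing function $\mathbb R^2\to\mathbb R$, and the output lies in $\{0,1\}$. The size of a circuit is its number of nodes. Logarithms are natural and $n$ is sufficiently large throughout.

\begin{theorem}\label{thm:lb}
There is an absolute constant $C$ such that the following holds. Let $3\le\alpha\le\beta\le n/\log^Cn$ and write $\beta=n^{1-\delta}$. Every monotone real circuit solving $\mathcal D(\mathcal T^-_\alpha,\mathcal T^+_\beta)$ has size $n^{\Omega(\delta+\delta^2\alpha)}$.
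\end{theorem}

\begin{theorem}\label{thm:ub}
For the same parameters, some monotone Boolean circuit of size $n^{O(\delta+\delta^2\alpha)}$ solves $\mathcal D(\mathcal T^-_\alpha,\mathcal T^+_\beta)$.
\end{theorem}

The implied constants are absolute, so $\delta$ may tend to zero. Theorem~\ref{thm:ub} is essentially the upper bound of~\cite{BM25}. We include a short proof of the uniform version stated here.

As an example, take $\alpha=n^{0.3}$ and $\beta=n^{0.9}$. The complexity is $\exp(\Theta(n^{0.3}\log n))$, while decreasing $\alpha$ until~\eqref{eq:old} holds gives only $\exp(n^{0.1-o(1)})$. In general, \eqref{eq:old} and $\beta\ge r\alpha$ force $\alpha<\sqrt{n/r}$. Without~\eqref{eq:old} we can determine the cost of an $r$-approximation up to logarithmic factors in the exponent.

\begin{corollary}\label{cor:approx}
\begin{enumerate}
\item For fixed $\varepsilon>0$ and all $3\le\alpha\le\beta\le n^{1-\varepsilon}$, the monotone complexity of $\GAP_{\alpha,\beta}$ is $n^{\Theta(\alpha)}$.
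\item For $1\le r\le n/\log^{C+1}n$, the largest monotone complexity of $\GAP_{\alpha,\beta}$ over all $\beta\ge r\alpha$ lies between $\exp(\Omega(n/(r\log^{C+1}n)))$ and $2^{O(n/r)}$.
\end{enumerate}
\end{corollary}

\begin{proof}
The first part follows from Theorem~\ref{thm:lb} and exhaustive search. For the lower bound in the second part, take $\beta=\lfloor n/\log^Cn\rfloor$ and $\alpha=\lfloor\beta/r\rfloor$, and note that $\delta^2\log n\ge1/\log n$. For the upper bound, split $[n]$ into $\lfloor r\rfloor$ nearly equal parts and search each part for an $\alpha$-clique.
\end{proof}

Two questions remain open. We do not determine the constant in the exponent. We also do not treat $\beta>n/\log^Cn$, where~\cite{BM25} still applies for some polylogarithmic values of $\alpha$. In particular, our proof does not reach cliques of linear size.

\subsection{Approximation method}

The arguments of~\cite{CKR22,BM25} approximate each gate by a short disjunction of clique indicators, and keep it short by replacing sunflowers with their cores. For a circuit of size $s$, each replacement must err on $\G_{n,p}$ with probability below $1/s$. Robust sunflower bounds pay a factor $\log s$ per vertex for so small an error, so the argument needs $(\beta/n)\log s<1$. This is the source of~\eqref{eq:old}.

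We never ask a sunflower for an exponentially small error. As in the lifting theorem of Garg, G\"o\"os, Kamath and Sokolov~\cite{GGKS20}, we first discard a few inputs at each gate, and then walk from the output towards the variables. At the current gate we hold a small set of vertices $K$, the \emph{core}, and a set $U$, the \emph{pool}. Roughly, two things happen with constant probability. The gate accepts the clique on $K$ together with a sparse random subset of $U$. It also rejects a random graph on $U$ joined completely to a clique on $K$. No input variable has both properties.

Moving to a child can halve these probabilities. We restore them in three steps.
\begin{enumerate}
\item The rejected graphs supply a new pool. On the union of the new pool and a sample of the old one, the rejection probability is close to one.
\item The accepted cliques in the old pool supply many candidate cores. Each of them has acceptance probability close to one on the new pool.
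\item Some candidate is a clique in the random graph on the old pool. It becomes the core, and its common neighbours in the new pool become the pool.
\end{enumerate}
Each step thins out a pool. Since the old core and pool are then forgotten, these losses do not accumulate along the walk.

\subsection{Spread families, cliques and independent sets}

A \emph{$\gamma$-random} subset contains each element independently with probability $\gamma$. A random set $\mathbf S$ is \emph{$\sigma$-spread} if $\Pr[T\subseteq\mathbf S]\le\sigma^{|T|}$ for every $T$. A \emph{value} of a random object is an outcome of positive probability. All $o(1)$ terms tend to zero with $n$, uniformly in the other parameters.

\begin{lemma}[Spread lemma~\cite{ALWZ21,FKNP21}]\label{lem:spread}
There is $\lambda=O(\log^2n)$ with the following property. If $\mathbf S\subseteq[n]$ is $\sigma$-spread and $\lambda\sigma\le\gamma\le1$, then a $\gamma$-random subset of $[n]$ contains a value of $\mathbf S$ with probability at least $1-n^{-2}$.
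\end{lemma}

Frankston, Kahn, Narayanan and Park~\cite{FKNP21} prove this with $\lambda=O(\log n)$ and probability $1/2$. The stated form follows by taking the union of $\lceil2\log_2n\rceil$ independent samples.

We work with the complement of the negative graph, so its cliques become independent sets. Graphs are identified with their edge sets. We need two ways of passing between random vertices and random edges. The first is a form of the comparison lemma of~\cite{BM25}.

\begin{lemma}\label{lem:clique}
Let $\mathcal K$ be a family of subsets of $[n]$ of size at most $j$. Let $R$ be $\xi$-random, let $H\sim\G_{n,1-\pi}$ be independent of $R$, and let $W$ be $\gamma$-random with $\gamma\le\xi\pi^j$. Then
\[
\Pr[\exists A\in\mathcal K:\ A\subseteq R,\ A\text{ is independent in }H]\ \ge\ \Pr[\exists A\in\mathcal K:\ A\subseteq W].
\]
\end{lemma}

\begin{proof}
Take $W$ independent of $R$ and $H$. The left event asks for an $A\in\mathcal K$ such that each $v\in A$ satisfies the condition ``$v\in R$, and $v$ has no neighbour in $A$ smaller than $v$''. Conditions at different vertices use disjoint random bits. One vertex at a time, replace all the conditions at $v$ by ``$v\in W$''.

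Fix the bits of the other vertices. Either the outcome is already determined, or it depends on whether the condition at $v$ holds for some $A$ in a nonempty list. This has probability at least $\xi\pi^j$ before the replacement and exactly $\gamma$ after it. So no replacement increases the probability.
\end{proof}

The second goes in the other direction. A \emph{looped graph} $F$ is a set of pairs (edges) and singletons (loops). We write $e(F)$ and $l(F)$ for their numbers, $V(F)$ for their union, and $F[S]$ for the members of $F$ contained in $S$.

\begin{theorem}\label{thm:avoid}
Let $0<\xi\le\log^{-80}n$ and $q_1>0$. Let $\bF$ be a random looped graph on $[n]$ such that
\[
\Pr[E\subseteq\bF]\le q_1^{e(E)}(2\xi)^{l(E)}\ \text{ for every }E,\qquad\text{and}\qquad q_1\,\E|\bF|\le\xi^{-1/4}.
\]
Then with probability $1-o(1)$, a $2\xi$-random set $S$ satisfies $F[S]=\emptyset$ for some value $F$ of $\bF$.
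\end{theorem}

A typical value of $\bF$ may have polynomially many edges inside $S$. The theorem, proved in Section~\ref{sec:avoid}, says that some value has none.

\subsection{Lower bounds for arbitrary edge density}

We prove the lower bound in the following form.

\begin{theorem}\label{thm:general}
Let $0<p<1$ and $\beta\ge1$, and suppose that $\xi:=(8\beta/n)^{1/16}\le\log^{-80}n$. Let $j=\lfloor\log(1/\xi)/\log(1/p)\rfloor$. A monotone real circuit that accepts $\mathcal T^+_\beta$ and rejects $\G_{n,p}$, each with probability at least $2/3$, has size greater than $\xi^{-(j+1)}$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
Take $C=1281$; we have not optimized constants. Then $\xi\le\log^{-80}n$ and $\log(1/\xi)\ge\delta\log n/17$. Since $\log(1/p)=2\log n/(\alpha-1)$, we have $j+1\ge\max\{1,\delta(\alpha-1)/34\}$. The size is therefore at least $n^{\max\{\delta/17,\ \delta^2(\alpha-1)/578\}}$.
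\end{proof}

\section{Approximating cliques}\label{sec:main}

In this section we prove Theorem~\ref{thm:general}, using Theorem~\ref{thm:avoid} and one lemma deferred to Section~\ref{sec:renewable}. Put
\[
q=1-p,\qquad J=j+1,\qquad b=3J\log n .
\]
We have $p^j\ge\xi\ge n^{-1/16}$. Also $qJ\le\log(1/\xi)+1\le\log n$, so
\begin{equation}\label{eq:qb}
qb\le3\log^2n .
\end{equation}

A \emph{positive input} is a set $x\subseteq[n]$, standing for the clique on $x$. A \emph{negative input} is a graph $H$, standing for its complement. For a gate $g$, we write $g(x)$ and $g(H)$ for its values on these graphs. A random positive input is a $\xi^{16}$-random set, and a random negative input is drawn from $\G_{n,q}$.

From now on, $R$ is a $\xi$-random subset of $[n]$, and $H^*\sim\G_{n,1-p^2}$ is independent of $R$.

\subsection{States}

\begin{definition}
For families $X$ of positive inputs and $Y$ of negative inputs, let
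\begin{align*}
\acc_\gamma(X;K,U)&=\Pr_W\big[\exists x\in X:\ x\subseteq K\cup W\big],\\
\rej(Y;K,U)&=\Pr_{H^*}\big[\exists H\in Y:\ H[K\cup U]\subseteq H^*[U]\big],
\end{align*}
where $W$ is a $\gamma$-random subset of $U$. A \emph{state} is a pair $(K,U)$ of disjoint subsets of $[n]$ with $|K|\le j$. Define
\[
\val(X,Y)=\max_{\text{states }(K,U)}\ \min\big\{\acc_{\xi^5}(X;K,U),\ \rej(Y;K,U)\big\}.
\]
\end{definition}

Both $\acc$ and $\rej$ are monotone and subadditive in the family. Moreover, $\acc$ is nondecreasing in $\gamma$ and in $U$.

\subsection{Renewable inputs}

The next two definitions describe the inputs that let us pass to a new pool $z$.

\begin{definition}\label{def:pos}
A set $z$ \emph{renews} $x$ in $X$ if for every $P\subseteq[n]$ with $|P|\le5b$ there is $K'\subseteq x$ with $|K'|\le j$ and
\[
\acc_{\xi^8}\big(X;K',z\setminus(x\cup P)\big)\ge0.99 .
\]
We call $x$ \emph{renewable in $X$} if a $\xi^3$-random $z$ renews it with probability at least $1-\sqrt\xi$.
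\end{definition}

\begin{definition}\label{def:neg}
Suppose $H[K]=\emptyset$. Let $M(H,K)$ be the set of vertices outside $K$ with no $H$-neighbour in $K$. A set $z$ \emph{renews} $(H,K)$ in $Y$ if there are $F\subseteq H$ and $P\subseteq[n]$, with $|F|\le2b$ and $|P|\le4b$, such that
\[
\E_R\ \rej\Big(Y;K,\ R\cap\big(S\cup(z\setminus(K\cup P))\big)\Big)\ge0.99
\]
for every $S\subseteq M(H,K)$ with $F[S]=\emptyset$. We call $H$ \emph{renewable in $Y$} if, for every $K$ with $|K|\le j$ and $H[K]=\emptyset$, a $\xi^2$-random $z$ renews $(H,K)$ with probability at least $1-\sqrt\xi$.
\end{definition}

Enlarging $X$ or $Y$ preserves renewability. The following lemma is the only place where exponentially small probabilities are needed.

\begin{lemma}\label{lem:few}
Let $X$ and $Y$ be any families, and let $g$ be any real-valued function on inputs.
\begin{enumerate}
\item[(a)] With probability at most $\xi^{2J}$, a random positive input $x$ lies in $X$ and is not renewable in $\{x'\in X:g(x')\ge g(x)\}$.
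\item[(b)] With probability at most $\xi^{2J}$, a random negative input $H$ lies in $Y$ and is not renewable in $\{H'\in Y:g(H')\le g(H)\}$.
\end{enumerate}
\end{lemma}

\subsection{Renewing a state}

\begin{lemma}\label{lem:renew}
Suppose every member of $X$ is renewable in $X'$, and every member of $Y$ is renewable in $Y'$. If $\val(X,Y)\ge1/4$, then $\val(X',Y')\ge1/2$.
\end{lemma}

\begin{proof}
Let $(K,U)$ attain $\val(X,Y)$. Let $S$ be a $2\xi$-random subset of $U$, and let $W$ be a $\xi^3$-random subset of $S$. Independently, let $z$ be a $\xi^2$-random subset of $[n]$.

\medskip\noindent\emph{Step 1: the new pool.}
For each outcome of $H^*$ in the event defining $\rej(Y;K,U)$, fix a witness $H\in Y$. It satisfies
\[
H[K]=\emptyset,\qquad U\subseteq M(H,K),\qquad H[U]\subseteq H^* .
\]
A witness exists with probability at least $1/4$, and each witness is renewable in $Y'$. By Markov's inequality, with probability $1-o(1)$ the set $z$ is such that the event ``a witness $H$ exists and $z$ renews $(H,K)$ in $Y'$'' has probability at least $1/5$ over $H^*$.

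Fix such a $z$, condition on this event, and let $\bF$ be the graph given by Definition~\ref{def:neg}. Since $\bF[U]\subseteq H^*$ and $1-p^2\le2q$, every nonempty edge set $E$ satisfies
\[
\Pr[E\subseteq\bF[U]]\le5(2q)^{|E|}\le(10q)^{|E|}.
\]
By~\eqref{eq:qb}, $10q|\bF|\le60\log^2n$. Theorem~\ref{thm:avoid} applies to $\bF[U]$, so with probability $1-o(1)$ we have $F[S]=\emptyset$ for some value $F$ of $\bF$.

Thus, with probability $1-o(1)$ over $(z,S)$, there is a set $P$ with $|P|\le4b$ such that $T:=z\setminus(K\cup S\cup P)$ satisfies
\begin{equation}\label{eq:step1}
\E_R\ \rej\big(Y';K,R\cap(S\cup T)\big)\ge0.99 .
\end{equation}

\medskip\noindent\emph{Step 2: candidate cores.}
The set $W$ is a $2\xi^4$-random subset of $U$. It therefore dominates the union of $\lfloor1/\xi\rfloor$ independent $\xi^5$-random subsets. As $\acc_{\xi^5}(X;K,U)\ge1/4$, the set $K\cup W$ contains a member of $X$ with probability $1-o(1)$. Let $\mathbf x$ be the first such member in some fixed order.

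We claim that, given $\mathbf x=x$, the set $z\setminus S$ renews $x$ in $X'$ with probability at least $1-\sqrt\xi$. Write $S=W\cup S'$, where $S'$ is an independent random subset of $U$ of the appropriate density. First condition only on $x\setminus K\subseteq W$. Then $z\setminus S$ contains each vertex outside $x$ independently, with probability at least $\xi^2(1-2\xi)\ge\xi^3$. Renewing $x$ is an increasing property that depends only on the vertices outside $x$, so it holds with probability at least $1-\sqrt\xi$.

It remains to condition on $K\cup W$ containing no earlier member of $X$. For fixed $z$, this event and the event that $z\setminus S$ renews $x$ are both decreasing in $(W\setminus x,S')$. By Harris's inequality~\cite{Har60}, the conditioning can only increase the probability of the latter. This proves the claim.

We can now fix $z,S,P,T$ so that~\eqref{eq:step1} holds and, with probability at least $0.99$ over $W$, the set $K\cup W$ contains some $x$ renewed in $X'$ by $z\setminus S$. Define
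\[
\mathcal K=\big\{K'\subseteq K\cup S:\ |K'|\le j,\ \acc_{\xi^8}(X';K',T)\ge0.99\big\}.
\]
Apply Definition~\ref{def:pos} to the set $P\cup K$, which has size at most $5b$. It shows that every such $x$ contains a member of $\mathcal K$. So $K\cup W$ contains a member of $\mathcal K$ with probability at least $0.99$.

\medskip\noindent\emph{Step 3: the new state.}
Sample $R$ and $H^*$. Since $\xi^3\le\xi p^{2j}$, Lemma~\ref{lem:clique} applies to the sets $K'\setminus K$ with $K'\in\mathcal K$. With probability at least $0.99$, some $K'\in\mathcal K$ satisfies
\[
K'\setminus K\subseteq R\cap S\qquad\text{and}\qquad H^*[K'\setminus K]=\emptyset .
\]
Choose such a $K'$ as a function of $R\cap S$ and $H^*[S]$, and put
\[
U'=\{v\in R\cap T:\ v\text{ has no $H^*$-neighbour in }K'\setminus K\}.
\]
Then $(K',U')$ is a state. Let $\mathsf a=\acc_{\xi^5}(X';K',U')$ and $\mathsf r=\rej(Y';K',U')$, and set both to zero if there is no such $K'$.

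Given $K'$, the set $U'$ is a random subset of $T$ of density $\xi p^{2|K'\setminus K|}\ge\xi^3$. Hence $\E[\mathsf a\mid K']\ge\acc_{\xi^8}(X';K',T)\ge0.99$, and so $\E\mathsf a\ge0.98$.

Let $R'=R\cap(S\cup T)$. By~\eqref{eq:step1}, with probability at least $0.98$ the set $K'$ exists and some $H\in Y'$ has $H[K\cup R']\subseteq H^*[R']$. Since $K'\cup U'\subseteq K\cup R'$, this $H$ satisfies
\[
H[K'\cup U']\subseteq H^*[(K'\setminus K)\cup U']=H^*[U'].
\]
The edges of $H^*$ inside $T$ are independent of $(K',U')$, so $\E\mathsf r\ge0.98$.

Some outcome therefore has $\mathsf a+\mathsf r\ge1.96$. For it, both numbers exceed $1/2$.
\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Suppose the circuit has $s\le\xi^{-J}$ nodes $g_1,\dots,g_s$, listed in topological order with the output last. Let $X_0$ and $Y_0$ consist of all positive and all negative inputs, and define
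\begin{align*}
X_i&=\big\{x\in X_{i-1}:\ x\text{ is renewable in }\{x'\in X_{i-1}:g_i(x')\ge g_i(x)\}\big\},\\
Y_i&=\big\{H\in Y_{i-1}:\ H\text{ is renewable in }\{H'\in Y_{i-1}:g_i(H')\le g_i(H)\}\big\}.
\end{align*}
By Lemma~\ref{lem:few}, each of $X_s$ and $Y_s$ has probability at least $1-s\xi^{2J}\ge1-\xi$. Call $g_i$ \emph{live} if for some real $\tau$,
\[
\val\big(X_i\cap\{g_i\ge\tau\},\ Y_i\cap\{g_i<\tau\}\big)\ge1/4 .
\]

\emph{The output is live.} A random positive input has expected size $8\beta$. By Chebyshev's inequality, it has at least $\beta$ elements with probability at least $5/6$. In that case it contains a uniformly random $\beta$-set, so by monotonicity it is accepted with probability at least $5/9$ overall. Take $\tau=1$, $K=\emptyset$ and $U=[n]$. A $\xi^5$-random set dominates a random positive input, and $H^*$ dominates a random negative input. So the two probabilities are at least $5/9-\xi$ and $2/3-\xi$.

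\emph{No input node is live.} For a constant node, one of the two families is empty. For the variable of a pair $\{u,v\}$, both families are nonempty only if $0<\tau\le1$. Then every $x$ in the first family contains $u$ and $v$, and every $H$ in the second contains the edge $\{u,v\}$. If $\{u,v\}\not\subseteq K$, then $\acc_{\xi^5}\le\xi^5$. If $\{u,v\}\subseteq K$, then $\rej=0$.

\emph{A live gate has a live child.} Let $g_i$ be live with threshold $\tau$, and let $h_1,h_2$ be its children. By the definition of $X_i,Y_i$ and Lemma~\ref{lem:renew}, some state $(K,U)$ has
\[
\acc_{\xi^5}\big(X_{i-1}\cap\{g_i\ge\tau\};K,U\big)\ge1/2,\qquad
\rej\big(Y_{i-1}\cap\{g_i<\tau\};K,U\big)\ge1/2 .
\]
For $m=1,2$, let $\tau_m$ be the largest value of $h_m$ on $X_{i-1}$ with $\acc_{\xi^5}(X_{i-1}\cap\{h_m\ge\tau_m\};K,U)\ge1/4$. Then the family $X_{i-1}\cap\{h_m>\tau_m\}$ has acceptance probability below $1/4$. By subadditivity, some $x$ has $g_i(x)\ge\tau$, $h_1(x)\le\tau_1$ and $h_2(x)\le\tau_2$.

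The gate is nondecreasing, so every $H$ with $g_i(H)<\tau$ has $h_1(H)<\tau_1$ or $h_2(H)<\tau_2$. By subadditivity again, $\rej(Y_{i-1}\cap\{h_m<\tau_m\};K,U)\ge1/4$ for some $m$. The families $X_i$ and $Y_i$ decrease with $i$, so $h_m$ is live.

Following live children from the output leads to a live input node, a contradiction.
\end{proof}

\section{Almost all inputs are renewable}\label{sec:renewable}

It remains to prove Lemma~\ref{lem:few} and Theorem~\ref{thm:avoid}. In both parts of the lemma we condition on a union formed from the input and the new pool, an idea taken from proofs of the spread lemma~\cite{FKNP21,MNSZ22}. We then extract a core by the usual maximality argument.

\subsection{Positive inputs}

\begin{proof}[Proof of Lemma~\ref{lem:few}(a)]
Write $X_x=\{x'\in X:g(x')\ge g(x)\}$. Let $z$ be $\xi^3$-random and independent of $x$, and let $z_0$ be a $\xi$-random subset of $z$. Call $(x,z_0)$ \emph{bad} if $x\in X$ and no $K'\subseteq x$ with $|K'|\le j$ has $\acc_{\xi^8}(X_x;K',z_0\setminus x)\ge0.99$.

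Subsampling avoids a union bound over $P$, much as in the disjointness protocol of H{\aa}stad and Wigderson~\cite{HW07}. Suppose $x\in X$ and $z$ fails to renew $x$ in $X_x$ because of a set $P$. Then $(x,z_0)$ is bad whenever $z_0\cap P=\emptyset$, which has probability at least $(1-\xi)^{5b}\ge e^{-J}$. We will show that
\begin{equation}\label{eq:bad}
\Pr[(x,z_0)\text{ is bad}]\le\xi^{3J}.
\end{equation}
By Markov's inequality, the probability in the lemma is then at most $e^J\xi^{3J}/\sqrt\xi\le\xi^{2J}$.

Condition on $Z=x\cup z_0$. Now $x$ is a random subset of $Z$ of density at most $\xi^{16}/\xi^4=\xi^{12}$. Since $z_0\setminus x=Z\setminus x$, being bad is a property of $x$ alone. Suppose the family $\mathcal B$ of bad sets has conditional probability greater than $\xi^{3J}$. Choose $K'$ maximizing
\[
\Pr[x\in\mathcal B,\ K'\subseteq x]\;\xi^{-9|K'|}.
\]
The maximum exceeds $\xi^{3J}$ and is at most $\xi^{3|K'|}$, so $|K'|\le j$. Condition further on $x\in\mathcal B$ and $K'\subseteq x$. By maximality, $x\setminus K'$ is now $\xi^9$-spread. Let $\tau$ be a median of $g(x)$ under this law. After conditioning also on $g(x)\le\tau$, or on $g(x)\ge\tau$, the set $x\setminus K'$ is still $2\xi^9$-spread.

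Split $Z$ uniformly at random into $Z_1$ and $Z_2$. By Lemma~\ref{lem:spread}, with probability at least $1-n^{-2}$ there is $x\in\mathcal B$ with $K'\subseteq x\subseteq K'\cup Z_1$ and $g(x)\le\tau$. Since $\xi^8/2\ge2\lambda\xi^9$, the same lemma gives
\[
\E\ \acc_{\xi^8}\big(X\cap\{g\ge\tau\};K',Z_2\big)\ge1-n^{-2}.
\]
So there is a split for which such an $x$ exists and this acceptance probability is at least $0.99$. But $X\cap\{g\ge\tau\}\subseteq X_x$ and $Z_2\subseteq(Z\setminus x)\cup K'$. Hence $x$ is not bad. This contradiction proves~\eqref{eq:bad}.
\end{proof}

\subsection{Negative inputs}

Applying the spread lemma to edges would multiply $q$ by a logarithm, and this would cost a logarithmic factor in the exponent. We only double the edge density, and then dispose of the few uncovered edges with Theorem~\ref{thm:avoid}. The next lemma bounds their number. It concerns a minimum fragment in the sense of Park and Pham~\cite{PP24}, and its proof uses Marton's coupling method~\cite{Mar96}.

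\begin{lemma}\label{lem:fragment}
Let $\nu$ and $\nu^*$ be product distributions on subsets of a finite set, in which element $i$ is absent with probability $s_i\in(0,1)$ and $s_i^2$ respectively. Suppose $\nu(\mathcal A)\ge e^{-b}$. Draw $\Lambda$ from $\nu$ conditioned on $\mathcal A$, and draw $\Lambda^*\sim\nu^*$ independently. Then
\[
\E\min\big\{|\Lambda'\setminus\Lambda^*|:\ \Lambda'\in\mathcal A,\ \Lambda'\subseteq\Lambda\cup\Lambda^*\big\}\le2b .
\]
\end{lemma}

\begin{proof}
Let $N=\Lambda\cup\Lambda^*$, and let $\pi_N$ and $\pi_N^*$ be the laws of $\Lambda$ and $\Lambda^*$ given $N$. Without the conditioning on $\mathcal A$, these would be product laws $\nu_N$ and $\nu_N^*$ on subsets of $N$. Their marginals $u_i$ and $u_i^*$ satisfy
\[
\frac{u_i}{1-u_i}=\frac1{s_i(1+s_i)},\qquad\frac{u_i^*}{1-u_i^*}=\frac{1+s_i}{s_i^2},
\]
so $u_i^*(1-u_i)\ge4u_i(1-u_i^*)$. The joint law of $(\Lambda,\Lambda^*)$ has Kullback--Leibler divergence at most $b$ from $\nu\times\nu^*$. By the chain rule,
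\[
\E\,\KL(\pi_N\|\nu_N)\le b,\qquad\E\,\KL(\pi_N^*\|\nu_N^*)\le b .
\]
For Bernoulli laws with means $y,y^*\in[0,1]$, the variational formula for divergence gives
\[
\KL(y\|u_i)+\KL(y^*\|u_i^*)\ge y-y^*-\log\big[(1-u_i+eu_i)(1-u_i^*+u_i^*/e)\big].
\]
The product in brackets equals $1+(e-1)\big(u_i(1-u_i^*)-u_i^*(1-u_i)/e\big)$, which is at most $1$. So the left side is at least $\max\{y-y^*,0\}$.

Fix $N$. Generate $\Lambda'\sim\pi_N$ and $\Lambda''\sim\pi_N^*$ one element at a time, using a common uniform variable for each element. If the conditional probabilities of including $i$ are $y$ and $y^*$, then $i\in\Lambda'\setminus\Lambda''$ with probability $\max\{y-y^*,0\}$. Summing over $i$ and using the chain rule,
\[
\E|\Lambda'\setminus\Lambda''|\le\KL(\pi_N\|\nu_N)+\KL(\pi_N^*\|\nu_N^*).
\]
Here $\Lambda'\in\mathcal A$ and $\Lambda'\subseteq N$, while $\Lambda''$ has the law of $\Lambda^*$ given $N$. Averaging over $N$ completes the proof.
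\end{proof}

\begin{lemma}\label{lem:core}
Let $Z\subseteq[n]$. Let $\nu$ be the law of the looped graph on $Z$ that contains each edge with probability $q$ and each loop with probability $\theta\le\xi$, all independently. Suppose $\nu(\mathcal A)\ge e^{-b}$. Then there is $F$ with $|F|\le2b$ such that, with probability at least $0.99$ over $R$ and $H^*$, some $\Lambda\in\mathcal A$ satisfies $F\subseteq\Lambda$ and $\Lambda[R]\subseteq F\cup H^*$.
\end{lemma}

\begin{proof}
If $\theta=0$ we ignore loops. Put $w(E)=q^{e(E)}\theta^{l(E)}$ and $\mathcal A_E=\{\Lambda\in\mathcal A:E\subseteq\Lambda\}$. Choose $F$ maximizing $\nu(\mathcal A_F)/(2^{|F|}w(F))$. The maximum lies between $e^{-b}$ and $2^{-|F|}$. Hence $|F|\le2b$ and $\nu(\mathcal A\mid F\subseteq\Lambda)\ge e^{-b}$.

Draw $\Lambda$ from $\nu$ conditioned on $\mathcal A_F$. By maximality, for every $E$,
\[
\Pr[E\subseteq\Lambda\setminus F]\le(2q)^{e(E)}(2\xi)^{l(E)} .
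\]
Apply Lemma~\ref{lem:fragment} to the edges and loops outside $F$, taking the edges of $\Lambda^*$ from $H^*$. We obtain $\Lambda'\in\mathcal A_F$, depending on $\Lambda$ and $\Lambda^*$, such that $\bF:=\Lambda'\setminus(F\cup\Lambda^*)$ lies in $\Lambda\setminus F$ and $\E|\bF|\le2b$.

Since $\Lambda$ is independent of $\Lambda^*$, the displayed bound holds for $\bF$ conditionally on each value of $\Lambda^*$. By~\eqref{eq:qb} and Markov's inequality, $2q\,\E[\,|\bF|\mid\Lambda^*]\le\xi^{-1/4}$ with probability $1-o(1)$. Now apply Theorem~\ref{thm:avoid}. With probability $1-o(1)$ over $\Lambda^*$ and an independent $2\xi$-random set $S$, some $\Lambda'\in\mathcal A_F$ has $\Lambda'[S]\subseteq F\cup\Lambda^*$.

Delete from $S$ the vertices that carry a loop of $\Lambda^*$. The remaining set is independent of $H^*$, and it contains each vertex independently with probability at least $2\xi(1-\xi)^2\ge\xi$. So it can be coupled to contain $R$, which gives the claim.
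\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:few}(b)]
Write $Y_H=\{H'\in Y:g(H')\le g(H)\}$. Fix $K$ with $|K|\le j$. Draw $H\sim\G_{n,q}$ conditioned on $H[K]=\emptyset$, and let $z$ be $\xi^2$-random and independent of $H$. Call $(H,z)$ \emph{bad} if $H\in Y$ and $z$ does not renew $(H,K)$ in $Y_H$. We show that this has probability at most $e^{-b}$. Markov's inequality and a union bound over $K$ then bound the probability in the lemma by
\[
(n+1)^j\,e^{-b}/\sqrt\xi\le n^{-J}\le\xi^{2J}.
\]

Let $Z=M(H,K)\cup(z\setminus K)$. Let $\Lambda(H,z)$ consist of $H[Z]$ together with a loop at each vertex of $Z\setminus M(H,K)$. Given $Z$, this looped graph has the law $\nu$ of Lemma~\ref{lem:core}, with
\[
\theta=\frac{(1-p^{|K|})\,\xi^2}{p^{|K|}+(1-p^{|K|})\,\xi^2}\le\frac{\xi^2}{p^j}\le\xi .
\]
Fix $Z$, and let $\mathcal A$ be the family of all $\Lambda(H,z)$ arising from bad pairs with this $Z$. It suffices to show that $\nu(\mathcal A)<e^{-b}$.

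Suppose not, and take $F$ from Lemma~\ref{lem:core}. Among the bad pairs with this $Z$ and with $F\subseteq\Lambda(H,z)$, choose one with $g(H)$ largest. Every member of $\mathcal A$ that contains $F$ is then of the form $\Lambda(H',z')$ with $H'\in Y_H$.

We check that the edges of $F$, which lie in $H$, and the set $P=V(F)$ satisfy Definition~\ref{def:neg}. Their sizes are at most $2b$ and $4b$. Let $S\subseteq M(H,K)$ contain no edge of $F$. It contains no loop of $F$ either, because these lie outside $M(H,K)$. So $S_0=S\cup(z\setminus(K\cup P))$ is a subset of $Z$ with $F[S_0]=\emptyset$.

Put $R'=R\cap S_0$. By Lemma~\ref{lem:core}, with probability at least $0.99$ some $\Lambda(H',z')\in\mathcal A$ with $H'\in Y_H$ has $\Lambda(H',z')[R']\subseteq H^*$. It has no loops on $R'$, so $R'\subseteq M(H',K)$. Together with $H'[K]=\emptyset$, this gives $H'[K\cup R']\subseteq H^*[R']$. Thus $z$ renews $(H,K)$ in $Y_H$, a contradiction.
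\end{proof}

\subsection{Proof of Theorem~\ref{thm:avoid}}\label{sec:avoid}

We first make $\bF$ small by subsampling. We then halve its size repeatedly, each time deleting a small random set of vertices. Put $\sigma=\xi^{1/20}\le\log^{-4}n$.

Generate $S$ as a $1/2$-random subset of a $4\xi$-random set $S_1$. Over both $S_1$ and $\bF$ we have $q_1\E|\bF[S_1]|\le4\xi^{3/4}$. So with probability $1-o(1)$, the set $S_1$ satisfies $q_1\E_{\bF}|\bF[S_1]|\le\xi^{1/2}$. Fix such an $S_1$, and let
\[
t=\min\{\lfloor2\xi^{1/2}/q_1\rfloor,\ n^2\},\qquad t_i=\lfloor t/2^i\rfloor .
\]
The event $\Omega_0=\{|\bF[S_1]|\le t\}$ has probability at least $1/2$. Both $tq_1$ and $2\xi$ are at most $\sigma^5$, so
\begin{equation}\label{eq:tspread}
t^{e(E)}\Pr[E\subseteq\bF]\le\sigma^{5|E|}\qquad\text{for every }E .
\end{equation}

We construct events $\Omega_0\supseteq\Omega_1\supseteq\cdots$ and looped graphs $\bF_i\subseteq\bF$, defined on $\Omega_i$, with $|\bF_i|\le t_i$. Start with $\bF_0=\bF[S_1]$, and suppose that $\bF_i$ is defined and $t_i\ge1$.

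Let $\zeta=15\lambda\sigma$. Call $E$ \emph{sufficient} if, with probability at least $1-n^{-2}$, a $\zeta$-random vertex set meets every member of $F\setminus E$ for some value $F$ of $\bF_i$. Let $\Omega_{i+1}\subseteq\Omega_i$ be the event that $\bF_i$ contains a sufficient $E$ with $|E|\le t_{i+1}$. On this event, let $\bF_{i+1}$ be such an $E$.

\begin{lemma}\label{lem:halve}
The event $\mathcal B=\Omega_i\setminus\Omega_{i+1}$ has probability at most $\sigma$.
\end{lemma}

\begin{proof}
Assume $\Pr[\mathcal B]>0$. For a vertex set $A$ and a looped graph $E$ on $A$, let
\[
\mathcal B(A,E)=\mathcal B\cap\{A\subseteq V(\bF_i),\ \bF_i[A]=E\}.
\]
Choose $(A,E)$ maximizing $\Pr[\mathcal B(A,E)]\,\sigma^{-|A|}\,t^{e(E)}$. The maximum is at least $\Pr[\mathcal B]$, and $|A|\le2t_i$.

We claim that $V(\bF_i)\setminus A$ is $15\sigma$-spread conditionally on $\mathcal B(A,E)$. Let $A'$ be disjoint from $A$. We may assume $|A\cup A'|\le2t$, since otherwise $A\cup A'$ is never contained in $V(\bF_i)$. At most $2t|A'|$ pairs and exactly $|A'|$ singletons inside $A\cup A'$ meet $A'$. Summing over all sets $E'$ of these and using maximality,
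\begin{align*}
\Pr[A'\subseteq V(\bF_i)\mid\mathcal B(A,E)]
&=\sum_{E'}\frac{\Pr[\mathcal B(A\cup A',E\cup E')]}{\Pr[\mathcal B(A,E)]}
\le\sigma^{|A'|}\sum_{E'}t^{-e(E')}\\
&\le\sigma^{|A'|}\,(1+1/t)^{2t|A'|}\,2^{|A'|}\le(15\sigma)^{|A'|}.
\end{align*}

By Lemma~\ref{lem:spread}, with probability at least $1-n^{-2}$ a $\zeta$-random set contains $V(F)\setminus A$ for some value $F$ of $\bF_i$ with $F[A]=E$. It then meets every member of $F\setminus E$. So $E$ is sufficient.

We have $E\subseteq\bF_i$ on $\mathcal B(A,E)\subseteq\mathcal B$. The definition of $\mathcal B$ therefore forces $|E|>t_{i+1}$. Hence $2|E|>t_i$ and $|A|<4|E|$. By~\eqref{eq:tspread},
\[
\Pr[\mathcal B]\le\Pr[E\subseteq\bF]\,\sigma^{-|A|}\,t^{e(E)}\le\sigma^{|E|}\le\sigma .\qedhere
\]
\end{proof}

Let $k=O(\log n)$ be the first index with $t_k=0$. By Lemma~\ref{lem:halve}, $\Pr[\Omega_k]\ge1/2-k\sigma>0$, so $\emptyset$ is a value of $\bF_k$.

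Sample independent $\zeta$-random sets $D_{k-1},\dots,D_0$ in this order. Suppose $D_{k-1}\cup\dots\cup D_{i+1}$ meets every member of some value of $\bF_{i+1}$; this holds vacuously for $i=k-1$. That value is sufficient at stage $i$. So with probability at least $1-n^{-2}$, adding $D_i$ gives a set that meets every member of some value of $\bF_i$.

With probability at least $1-kn^{-2}$, the union of all the $D_i$ therefore meets every member of $F[S_1]$ for some value $F$ of $\bF$. This union has density at most $k\zeta=O(1/\log n)\le1/2$, so it can be coupled to be disjoint from $S$. Then $F[S]=\emptyset$. \qed

\section{The upper bound}

The circuit searches exhaustively for a small clique inside a fixed set of vertices.

\begin{proof}[Proof of Theorem~\ref{thm:ub}]
If $\delta\ge1/2$, search the whole graph for an $\alpha$-clique. This takes size $n^{O(\alpha)}=n^{O(\delta^2\alpha)}$.

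Otherwise, let
\[
\ell=1+\lceil2\delta(\alpha-1)\rceil\le\alpha,\qquad m=\min\{n,\lceil8\ell n^\delta\rceil\},
\]
and accept if the first $m$ vertices contain an $\ell$-clique. Since $\binom m\ell\le(9en^\delta)^\ell$ and $n^\delta\to\infty$, the circuit has size $n^{O(\delta\ell)}=n^{O(\delta+\delta^2\alpha)}$.

If $m=n$, every $\beta$-clique is accepted. If $m<n$, the number of vertices of a random $\beta$-clique among the first $m$ is hypergeometric, with mean at least $8\ell$ and variance at most its mean. By Chebyshev's inequality, it is at least $\ell$ with probability at least $5/6$.

Finally, $p^{(\ell-1)/2}\le n^{-2\delta}$. So the circuit accepts $\mathcal T^-_\alpha$ with probability at most
\[
\binom m\ell p^{\binom\ell2}\le(9en^{-\delta})^\ell=o(1).\qedhere
\]
\end{proof}

\end{document}
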